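\documentclass[12pt,reqno]{amsart}
\title[A Superrigidity Principle for Unitary Representations]{A Superrigidity Principle for Unitary Representations of $SL_n(\mathbb{Z})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}

\begin{document}

\begin{abstract}
We show that slowly decaying unitary representations of $SL_n(\Z)$ are superrigid. Let $\sigma$ be irreducible, and suppose that the representation of $SL_n(\R)$ induced from it is not an $L^{40}$ representation. Then $\sigma$ is either the tensor product of a representation of $SL_n(\R)$ with a representation of finite image, or it is induced from a proper parabolic subgroup. The exponent does not depend on $n$, whereas the integrability parameters of non-trivial irreducible representations reach $2(n-1)$. We deduce this from a description of all unitary representations of $SL_n(\Z)$ of rank less than $n/18$, for a notion of rank modelled on Howe's. As an application, for $n\ge 19$ the part of the unitary dual of $SL_n(\Z)$ above the parameter $n+2$ is of Type I.
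\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in a simple Lie group $G$. Representations of $G$ restrict to $\Gamma$, and one would like to know how much of the representation theory of $\Gamma$ is obtained in this way. In finite dimensions and in higher rank, the answer is superrigidity. For $SL_n(\Z)$, $n\ge3$, it says that an irreducible finite dimensional representation is the tensor product of a representation of $SL_n(\R)$ with a representation of finite image \cite{BMS,Mar}. For unitary representations on Hilbert spaces nothing so simple can hold. The lattice is not of Type I \cite{Tho}, so its unitary dual has no reasonable parametrization. Irreducible representations of $G$ outside the discrete series do stay irreducible on $\Gamma$ \cite{CS}. But Gorfine \cite{Gor}, proving a conjecture of Bekka and Valette \cite{BV}, showed that restrictions from $G$ are not even dense in the Fell topology.

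Behind Gorfine's theorem is the filtration of $\hat G$ by the closed sets $\hat G_p$, which are defined by the integrability of matrix coefficients. This filtration can be carried over to the lattice. We prove that above a fixed level of it, superrigidity returns. Throughout the paper $n\ge3$, $G=SL_n(\R)$, and $\Gamma$ is a subgroup of finite index in $SL_n(\Z)$.

\begin{definition}
A unitary representation of $G$ is an \textbf{$L^p$ representation} if the matrix coefficients of some dense subspace lie in $L^p(G)$. For a unitary representation $\sigma$ of $\Gamma$, let $p(\sigma)$ be the infimum of the $p\ge2$ for which $\Ind_\Gamma^G\sigma$ is an $L^p$ representation.
\end{definition}

Equivalently, $p(\sigma)$ is the least $p$ such that $\Ind_\Gamma^G\sigma$ is supported on $\hat G_p$ \cite{SW,dLS}. It is large when the spectral gap of $\sigma$ is small. If $\sigma$ has no invariant vectors then $p(\sigma)\le 2(n-1)$ \cite{Oh}. Our main result is the following.

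\begin{theorem}[Theorem \ref{main}]\label{mainIntro}
Let $\sigma$ be an irreducible unitary representation of $\Gamma$ with $p(\sigma)\ge40$. Then one of the following holds.
\begin{enumerate}
\item $\sigma\cong\pi|_\Gamma\otimes\phi$, where $\pi\in\hat G$ and $\phi$ has finite image.
\item $\sigma$ is induced from $\Gamma\cap P$, for a proper rational parabolic subgroup $P$.
\end{enumerate}
\end{theorem}

Both alternatives occur with $p(\sigma)=2(n-1)$, as the representations of $SL_n(\Z)$ on $L^2(\mathbb P^{n-1}(\R))$ and on $\ell^2(\mathbb P^{n-1}(\Q))$ show. We have not optimized the number $40$. What matters is that it is independent of $n$, so that the theorem covers all of the interval $[2,2(n-1)]$ except for a piece of bounded length.

The theorem follows from a more precise one, which also describes the inducing representation. Consider an off-diagonal rectangle of entries in $SL_n(\Z)$. It is a free abelian group, and its characters are real matrices modulo integer matrices. We say that $\sigma$ has \textit{rank at most $r$} if the spectrum of every such subgroup is concentrated on matrices which, up to a rational matrix, have rank at most $r$ (definition \ref{rank}). For subspaces $R\subset\Q^n$ and $R'\subset(\Q^n)^*$, let $\Gamma_{R,R'}$ be the subgroup of $\Gamma$ preserving both, and let $S_{R,R'}$ be the subgroup of $G$ fixing both pointwise.

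\begin{theorem}[Theorem \ref{classification}]\label{classIntro}
Let $n>18r$. A unitary representation of $\Gamma$ has rank at most $r$ if and only if it is a direct sum of representations $\Ind_{\Gamma_{R,R'}}^\Gamma\tau$ of the following kind: $\dim R+\dim R'\le r$, and on a finite index subgroup of $S_{R,R'}\cap\Gamma$ the representation $\tau$ agrees with a unitary representation of $S_{R,R'}$ of rank at most $r-\dim R-\dim R'$.
\end{theorem}

The idea of the proof is to pick a real representative of the spectrum in a canonical way, and to exponentiate it to a representation of the real group. The difficulty is that the matrices of small rank are dense in the dual torus, and that the spectral measure is only quasi-invariant, so no classification of invariant measures applies. We use instead the Zariski closure over $\Q$ of a point of the spectrum. It takes countably many values, so it defines a system of imprimitivity, and small rank forces the stabilizers of this system to be very large. The spectrum is therefore algebraically generic away from a few rational directions. These directions turn out to be independent of the rectangle, and they are the subspaces $R$ and $R'$.

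At the top of the filtration the answer becomes a short list, and the unitary dual of $\Gamma$ behaves like that of a Type I group.

\begin{theorem}[Theorem \ref{top}]\label{topIntro}
Let $n\ge19$, and let $\sigma$ be irreducible with $p(\sigma)\ge n+2$. Then either $\sigma\cong\pi|_\Gamma\otimes\phi$ with $\pi$ of rank at most one and $\phi$ of finite image, or $\sigma$ is induced from a finite image representation of the stabilizer of a rational line or hyperplane. All these $\sigma$ belong to the spectrum of one Type I ideal of $C^*(\Gamma)$.
\end{theorem}

The notion of rank is due to Howe \cite{How82}. For groups over local fields, the representations of small rank were classified by Howe, Li and Scaramuzzi \cite{How82,Li,Sca}, and Howe studied automorphic forms of small rank in \cite{How81}. For the lattice itself, the closest rigidity theorems we know are Bekka's classification of the finite factor representations of $SL_n(\Z)$ \cite{Bek07} and the theorems of Boutonnet and Houdayer \cite{BoH}. These do not identify infinite dimensional irreducible representations up to equivalence. Representations of $SL_n(\Z)$ induced from parabolic subgroups were used by Bekka to construct infinite characters \cite{Bek19}. Spectral measures on tori have long served in the study of $SL_n(\Z)$, see \cite{Bur,Bek07}. The last step of our proof, in which the elementary relations produce a representation of the real group and a finite remainder, follows the plan of Steinberg's proof of finite dimensional superrigidity \cite{Ste}. Our method needs large unipotent subgroups, and says nothing about cocompact lattices.

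\subsection{Structure of the Paper}
Section \ref{sec2} fixes the terminology and defines rank. In section \ref{sec3} we relate rank to integrability, and deduce theorem \ref{mainIntro} from theorem \ref{classIntro}. Section \ref{sec4} contains the proof of theorem \ref{classIntro}, and section \ref{sec5} that of theorem \ref{topIntro}.

\section{Preliminaries}\label{sec2}

Representations are unitary, strongly continuous, and act on separable Hilbert spaces. For induction, weak containment and Mackey's imprimitivity theorem we refer to \cite{BHV,Fol}. We write $\ee(t)=\exp(2\pi it)$ and $[a,b]=aba^{-1}b^{-1}$.

\subsection{Observables}
An \textit{observable} is a projection valued measure on a standard Borel space, and we speak of it as of a random variable. A property holds \textit{almost surely} if the projection attached to its failure is zero. It holds almost surely \textit{on a subspace} if this projection kills the subspace. A Borel function of an observable is an observable, and countably many commuting observables have a joint distribution. A representation of a locally compact abelian group defines an observable with values in the dual group, its \textit{spectral variable}.

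\subsection{Rectangles and Rank}
Let $E=\Q^n$. Subspaces of $E$ and $E^*$ are $\Q$-subspaces. For $y\in E$ and $x\in E^*$ we denote by $y\otimes x$ the endomorphism $v\mapsto x(v)y$.

A \textit{rectangle} is a pair of subspaces $Y\subset E$, $X\subset E^*$ that annihilate each other. It defines the vector group $N_\R=1+(Y\otimes X)_\R\subset G$ and the lattice $N_\Gamma=N_\R\cap\Gamma$ in it. A \textit{form} is a $\Q$-bilinear map $b:Y\times X\to\R$, which we also view as a linear functional on $(Y\otimes X)_\R$. Its rank is the rank of its matrix over $\R$. We identify the dual of $N_\R$ with the space of forms, by $\chi_b(1+u)=\ee(b(u))$.

\begin{definition}[Rank]\label{rank}
A form $b$ is a \textbf{lift} of a character $\beta$ of $N_\Gamma$ if $\beta^{-1}\chi_b$ has finite order on $N_\Gamma$. The \textbf{rank} of $\beta$ is the least rank of a lift. A representation of $\Gamma$ has \textbf{rank at most $r$} if for every rectangle the spectral variable of $N_\Gamma$ has rank at most $r$ almost surely. A representation of a closed subgroup $S\subset G$ of the form $S_{R,R'}$ has rank at most $r$ if the same holds for the spectral variable of every $N_\R\subset S$.
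\end{definition}

The lifts of $\beta$ make up one class modulo rational forms. If $Y'\subset Y$ and $X'\subset X$, a \textit{lift of $\beta$ on $Y'\times X'$} means a lift of the restriction of $\beta$ to the smaller rectangle. The lifts of $\beta$ can be enumerated by Borel functions of $\beta$, and there are only countably many subspaces and $\Q$-varieties. For this reason all the sets and maps defined below are Borel.

\subsection{Generic Subspaces}
For a form $b$, let $\col(b)\subset\Hom(X,\R)$ be the real span of the functionals $b(y,\cdot)$, and let $\row(b)\subset\Hom(Y,\R)$ be the real span of the functionals $b(\cdot,x)$. Both have dimension equal to the rank of $b$.

\begin{definition}
A real subspace of $\Hom(Y,\R)$ is \textbf{$d$-generic} if none of its non-zero elements vanishes on a $d$-dimensional subspace of $Y$.
\end{definition}

This property passes to real subspaces, and to restrictions to subspaces of $Y$. We will use two more remarks.
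\begin{enumerate}
\item[(G1)] If $\row(b)$ is $d$-generic and $\dim Y'\ge d$, then $\col(b|_{Y'\times X})=\col(b)$. Indeed, restriction to $Y'$ is injective on $\row(b)$, so the rank does not drop.
\item[(G2)] An element of a $d$-generic space that takes rational values on a subspace of dimension greater than $d$ is zero. Indeed, it vanishes on a hyperplane of that subspace.
\end{enumerate}

\subsection{The Groups $S_{R,R'}$}\label{groupsS}
Fix $R\subset E$ and $R'\subset E^*$, and put $S=S_{R,R'}$. Call a rectangle \textit{admissible} if $Y\subset R'^\perp$ and $X\subset R^\perp$. A pair $(y,x)$, and the transvections $1+t\,y\otimes x$, are admissible if $(\Q y,\Q x)$ is an admissible rectangle.

Choose a basis $e_1,\dots,e_n$ of $E$ in which $R$ and $R'^\perp$ are coordinate subspaces, and write $e_{ij}(t)=1+t\,e_i\otimes e_j^*$ for $i\neq j$. This transvection is admissible when $e_i\in R'^\perp$ and $e_j\notin R$. Let $M$ be the set of $i$ with $e_i\in R'^\perp\setminus R$, so that $m=|M|\ge n-\dim R-\dim R'$. Then $S=SL_m(\R)\ltimes U$, where $SL_m(\R)$ is the block with indices in $M$, and $U$ is the unipotent group generated by the other admissible $e_{ij}(t)$. We assume that $m\ge3$ and $1,2\in M$.

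\begin{lemma}\label{structure}
\begin{enumerate}
\item The group $S$ is presented by the admissible $e_{ij}(t)$, the relations
\begin{gather*}
e_{ij}(s)e_{ij}(t)=e_{ij}(s+t),\qquad [e_{ij}(s),e_{jk}(t)]=e_{ik}(st)\quad(i\ne k),\\
[e_{ij}(s),e_{kl}(t)]=1\quad(j\ne k,\ i\ne l),
\end{gather*}
and the relations that hold between the $e_{12}(t)$ and $e_{21}(t)$ in $SL_2(\R)$. A homomorphism from $S$ to a topological group is continuous if it is continuous on each $e_{ij}(\R)$.
\item The group $S\cap\Gamma$ is a finite union of sets $\langle z_1\rangle\cdots\langle z_l\rangle\gamma$, where the $z_i\in\Gamma$ are admissible transvections.
\end{enumerate}
\end{lemma}

\begin{proof}
For $SL_m(\R)$, (1) is Steinberg's presentation \cite[\S9]{Mil}. The displayed relations also put the elements of $U$ in normal form, and determine the action of the generators of $SL_m(\R)$ on $U$. Continuity holds because an element near the identity is a fixed product of generators whose parameters depend continuously on it.

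By Carter and Keller \cite{CK}, $SL_m(\Z)$ is a finite product of cyclic groups generated by elementary matrices. Hence the group of integral points of $S$ in our basis is such a product, $\langle u_1\rangle\cdots\langle u_l\rangle$. It is commensurable with $S\cap\Gamma$, so it has a normal subgroup of finite index $k$ contained in $\Gamma$. Divide each exponent by $k$ and move the remainders to the right. This gives (2), with each $z_i$ one of finitely many conjugates of $u_i^k$.
\end{proof}

\section{Unitary Superrigidity}\label{sec3}

We now state the two main theorems, and show that the second implies the first.

\begin{theorem}\label{main}
Let $\sigma$ be an irreducible representation of $\Gamma$ with $p(\sigma)\ge40$. Then either $\sigma\cong\pi|_\Gamma\otimes\phi$ with $\pi\in\hat G$ and $\phi$ of finite image, or $\sigma$ is induced from $\Gamma\cap P$ for a proper rational parabolic subgroup $P$.
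\end{theorem}

\begin{theorem}\label{classification}
Let $r\ge0$ and $n>18r$. A representation of $\Gamma$ has rank at most $r$ if and only if it is a direct sum of representations $\Ind_{\Gamma_{R,R'}}^\Gamma\tau$ such that $\dim R+\dim R'\le r$, and $\tau$ agrees on a finite index subgroup of $S_{R,R'}\cap\Gamma$ with a representation $\pi$ of $S_{R,R'}$ of rank at most $r-\dim R-\dim R'$.

Moreover, the decomposition can be chosen so that each $\pi$ takes values in the von Neumann algebra generated by $\tau$, and
\begin{equation}\label{cov}
\tau(\gamma)\pi(g)\tau(\gamma)^{-1}=\pi(\gamma g\gamma^{-1})\qquad(\gamma\in\Gamma_{R,R'},\ g\in S_{R,R'}).
\end{equation}
\end{theorem}

The link between the two is the next proposition. The parts of its proof that concern $G$ alone are adapted from \cite{How82,Sca,Oh}. Let $L_r\cong SL_{r+2}(\R)$ be the upper left block of $G$.

\begin{proposition}\label{decay}
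Let $r\ge 0$ and $n\ge2r+3$.
\begin{enumerate}
\item Every representation of $\Gamma$ is a sum $\sigma_1\oplus\sigma_2$, where $\sigma_1$ has rank at most $r$ and the restriction of $\Ind_\Gamma^G\sigma_2$ to $L_r$ is tempered.
\item A representation of $G$ whose restriction to $L_r$ is tempered is an $L^p$ representation for every
\[p>p_r=\frac{2n(n-1)}{(r+1)(n-r-1)}.\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\sigma$ act on $H$. Realize $\Pi=\Ind_\Gamma^G\sigma$ by right translations on functions $F:G\to H$ with $F(\gamma g)=\sigma(\gamma)F(g)$. Put $k=r+1$. In this paragraph we allow rectangles made of real subspaces. For $\dim Y=\dim X=k$, let $P_{Y,X}$ be the spectral projection of $\Pi|_{N_\R}$ on the degenerate forms. Consider the larger rectangle $(X^\perp,X)$. Its spectral measure is quasi-invariant under $SL(X^\perp)$, which is transitive on the forms of rank $k$ because $n-k>k$. On these forms the measure is therefore absolutely continuous, and almost all of them are non-degenerate on $Y\times X$. So $P_{Y,X}$ is the projection on the forms of rank less than $k$ on $X^\perp\times X$, and it does not depend on $Y$. By symmetry it does not depend on $X$ when $Y$ is fixed. Two subspaces $X,X'$ with $\dim(X+X')=k+1$ admit a common $Y$. Hence all the $P_{Y,X}$ are equal to a single projection $P$, which commutes with $G$.

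Let $H_1$ be the closed span of the vectors $F(1)$, where $F$ runs over the G\aa rding vectors in the range of $P$. Such an $F$ is a smooth function, and $F(g)=(\Pi(g)F)(1)$. So $H_1$ is $\Gamma$-invariant and $F$ takes values in $H_1$. Let $\sigma_1$ and $\sigma_2$ be the representations on $H_1$ and $H_1^\perp$.

Fix a rational rectangle, and let $Q$ be the spectral projection of $\sigma|_{N_\Gamma}$ on the characters of rank greater than $r$. Each $k\times k$ minor defines a constant coefficient differential operator on $N_\R$, and this operator kills $F$. Thus $QF|_{N_\R}$ is a smooth vector of $\Ind_{N_\Gamma}^{N_\R}(QH)$ whose spectral measure lives on forms of rank at most $r$. On the other hand, the restriction of this induced representation to $N_\Gamma$ is a multiple of $QH$, so its spectral measure lives on forms of rank greater than $r$. Hence $QF(1)=0$, and $\sigma_1$ has rank at most $r$.

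The projection $P$ vanishes on $\Ind_\Gamma^G\sigma_2$. The group $L_r$ normalizes a rectangle of size $(r+2)\times(r+1)$, whose spectrum in this representation is then concentrated on the forms of full rank. These make up one $L_r$-orbit, with abelian stabilizers. By the imprimitivity theorem the restriction to $L_r$ is induced from an abelian subgroup, so it is tempered.

(2) Let $\Pi$ be the representation, and let $L$ be a product of $s=\lfloor n/(r+2)\rfloor$ disjoint coordinate blocks of size $r+2$. Then $\Pi$ is tempered on each block. It is therefore tempered on $L$, since the reduced $C^*$-algebras of the blocks are nuclear. By \cite[Theorem~2]{CHH}, the matrix coefficient on $L$ of two unit vectors is at most $\sqrt{d_1d_2}\,\Xi_L$. Here $\Xi_L$ is Harish-Chandra's function, and $d_1,d_2$ are the dimensions spanned by the orbits of the vectors under $L\cap SO(n)$.

A diagonal element $a=\mathrm{diag}(e^{t_1},\dots,e^{t_n})$ of $G$ is the product of an element of $L$ and an element centralizing $L$. So for $SO(n)$-finite vectors $v,w$, for $k_1,k_2\in SO(n)$ and for $\epsilon>0$, the standard estimate of $\Xi_L$ gives
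\[|\langle\Pi(k_1ak_2)v,w\rangle|\le C_{v,w,\epsilon}\exp\Big(-(\tfrac12-\epsilon){\sum}'|t_i-t_j|\Big),\]
where the sum is over the pairs $i<j$ that lie in a common block. By averaging over the choice of blocks, for each $a$ some choice satisfies
\[{\sum}'|t_i-t_j|\ \ge\ \frac{s(r+2)(r+1)}{n(n-1)}\sum_{i<j}|t_i-t_j|\ \ge\ \frac2{p_r}\sum_{i<j}|t_i-t_j|.\]
The density of Haar measure in Cartan coordinates is at most a constant times $\exp\sum_{i<j}|t_i-t_j|$, and the claim follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $r=\lfloor(n-1)/18\rfloor$. Then $18r<n\le18(r+1)$ and $n-r-1\ge\frac{17}{18}(n-1)$, so $p_r\le 648/17<40$. By proposition \ref{decay} and irreducibility, $\sigma$ has rank at most $r$. By theorem \ref{classification}, $\sigma\cong\Ind_{\Gamma_{R,R'}}^\Gamma\tau$. If $R$ or $R'$ is non-zero, its stabilizer is a proper parabolic subgroup containing $\Gamma_{R,R'}$, and we induce in stages.

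Otherwise $\sigma=\tau$ and $\pi$ is a representation of $G$. By \eqref{cov}, the operators $\phi(\gamma)=\pi(\gamma)^{-1}\sigma(\gamma)$ commute with $\pi(G)$. So $\phi$ is a representation, and its image is finite. Together $\pi$ and $\phi$ form an irreducible representation of $G\times\phi(\Gamma)$, which is an outer tensor product of irreducible representations.
\end{proof}

\section{Proof of theorem \ref{classification}}\label{sec4}

One direction is quick. Suppose that $\sigma=\Ind_{\Gamma_{R,R'}}^\Gamma\tau$ is as in the theorem, and let $(Y,X)$ be a rectangle. On the space of $\tau$, the spectral variable almost surely has a lift of rank at most $r-\dim R-\dim R'$ on $(Y\cap R'^\perp)\times(X\cap R^\perp)$. Extend it to a lift on $Y\times X$. This adds at most $\dim R'$ rows and $\dim R$ columns, so the extension has rank at most $r$. The same holds on every translate of the space of $\tau$, and so $\sigma$ has rank at most $r$.

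For the converse, fix a representation $(\sigma,H)$ of rank at most $r$, where $n>18r$. We assume $r\ge1$, and return to $r=0$ at the end.

\subsection{Stabilizers Are Large}

\begin{lemma}\label{translation}
Let $(Y,X)$ be a rectangle, $\mathfrak k\subset Y\otimes X$ a subspace, and $\xi\ne0$ a vector such that $\langle\sigma(1+u)\xi,\xi\rangle=0$ whenever $1+u\in N_\Gamma$ and $u\notin\mathfrak k$. Let $\mu$ be the spectral measure of $\xi$. Then $\mu$-almost every $\beta$ has a lift $b$ such that $b+m$ has rank at most $r$ for every form $m$ vanishing on $\mathfrak k$. In particular, every such $m$ has rank at most $r$.
\end{lemma}

\begin{proof}
If $m$ vanishes on $\mathfrak k$, translation by $\chi_m$ does not change the Fourier coefficients of $\mu$, so it preserves $\mu$. By Fubini's theorem, for $\mu$-almost every $\beta$ the character $\beta\chi_m$ has rank at most $r$ for Lebesgue almost every such $m$. As $\beta$ has countably many lifts, there is one lift $b$ such that $b+m$ has rank at most $r$ on a set of positive measure. The condition is polynomial in $m$, so it holds for all $m$. For the last statement, divide $b+tm$ by $t$ and let $t\to\infty$.
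\end{proof}

Given a decomposition $V=W\oplus W'$, we view $SL(W)$ as a subgroup of $SL(V)$ acting trivially on $W'$. The second half of the next proof is a variant of an argument of Flanders \cite{Fla}.

\begin{lemma}\label{large}
Let $E=V\oplus V'$, and let $\mathbf A\subset SL(V)$ be an algebraic $\Q$-subgroup. Suppose that some $\xi\ne0$ is orthogonal to $\sigma(\gamma)\xi$ for all $\gamma\in\Gamma\cap SL(V)$ outside $\mathbf A$. Then there is a decomposition $V=W\oplus W'$ with $\dim W'\le2r$ and $SL(W)\subset\mathbf A$.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset\mathrm{End}(V)$ be the Lie algebra of $\mathbf A$, and $\mathfrak a^\perp$ its annihilator for the trace form. On any rectangle $(Y,X)$ of $V$, an element $m\in\mathfrak a^\perp$ defines the form $(y,x)\mapsto x(my)$. If $1+u\in\mathbf A$ and $u^2=0$, then $u\in\mathfrak a$. So lemma \ref{translation} applies to $\mathfrak k=\mathfrak a\cap(Y\otimes X)$, and this form has rank at most $r$.

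Choose $m_0\in\mathfrak a^\perp$ and a rectangle with $\dim Y=\dim X=s$ on which $m_0$ has an invertible matrix $D$, with $s$ as large as possible. Then $0\le s\le r$. Put
\[W'=Y+m_0Y,\qquad W=(X+m_0^*X)^\perp.\]
The pairing of $Y\oplus m_0Y$ with $X\oplus m_0^*X$ has the invertible matrix $\left(\begin{smallmatrix}0&D\\D&*\end{smallmatrix}\right)$. So $V=W\oplus W'$ and $\dim W'=2s$.

Take non-zero $y\in W$ and $x\in W'^\perp$ with $x(y)=0$. Then $(Y+\Q y,X+\Q x)$ is a rectangle of size $s+1$, so every element of $\mathfrak a^\perp$ is degenerate on it. The matrix of $m_0$ there is $\mathrm{diag}(D,x(m_0y))$, whence $x(m_0y)=0$. For $m\in\mathfrak a^\perp$, the determinant of $m_0+tm$ is then $t\det(D)\,x(my)+O(t^2)$, whence $x(my)=0$. This shows that $y\otimes x\in\mathfrak a$, and such elements span the Lie algebra of $SL(W)$.
\end{proof}

\subsection{Generic Lifts}

\begin{lemma}\label{lifts}
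Let $(Y,X)$ be a rectangle with $\dim Y\ge7r$, and $\beta$ its spectral variable. Almost surely there are a subspace $Y_1\subset Y$ of codimension at most $2r$ and a lift of $\beta$ on $Y_1\times X$ that has rank at most $r$ and an $r$-generic row space.
\end{lemma}

\begin{proof}
Let $\mathbf M$ be the affine space of forms on $Y\times X$. Attach to $\beta$ the smallest $\Q$-subvariety of $\mathbf M$ that contains a given lift. Its class modulo rational translations depends only on $\beta$, and there are countably many classes. So we may fix a $\beta$ of rank at most $r$ whose class has a non-zero spectral subspace. Let $b$ be a lift of rank at most $r$, and $Z$ its $\Q$-Zariski closure. Every point of $Z$ has rank at most $r$.

Choose a complement to $Y$ in $E$. Then $SL(Y)$ normalizes the rectangle and acts trivially on $X$. Let $\tilde{\mathbf A}$ be the stabilizer of $Z$ in $SL(Y)\ltimes\mathbf M$, and $\mathbf A$ its image in $SL(Y)$. An element of $\Gamma\cap SL(Y)$ outside $\mathbf A$ moves the class of $Z$, so it takes the spectral subspace of this class to an orthogonal one. By lemma \ref{large}, $\mathbf A$ contains $SL(Y_1)$ for some decomposition $Y=Y_1\oplus Y_2$ with $\dim Y_2\le2r$.

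In characteristic zero, Levi subgroups exist over the base field and are conjugate under the rational points of the unipotent radical \cite{Mos}. A Levi subgroup of the preimage of $SL(Y_1)$ in $\tilde{\mathbf A}$ is a Levi subgroup of $SL(Y_1)\ltimes\mathbf M$. Hence there is a rational form $q$ such that $Z+q$ is invariant under the linear action of $SL(Y_1)$.

Let $b_1$ be the restriction of $b+q$ to $Y_1\times X$, and $\rho$ its rank. All translates of $b+q$ by rational points of $SL(Y_1)$ have the same $\Q$-Zariski closure. Consequently the rank of $b_1$ on $Y'\times X$, for $Y'\subset Y_1$, depends only on $\dim Y'$. It is therefore $\min(\rho,\dim Y')$, and $\row(b_1)$ is $\rho$-generic.

It remains to see that $\rho\le r$. Since $\dim Y_1\ge2r+2$, there is an endomorphism $u$ of $Y_1$ of rank $r+1$ with $u^2=0$. Extend it by zero on $Y_2$. For every $t$, the form $(y,x)\mapsto b(y,x)+t\,b_1(uy,x)$ lies in $Z$. So $b_1$ has rank at most $r$ on $uY_1\times X$, that is, $\min(\rho,r+1)\le r$.
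\end{proof}

Let $C(\beta)\subset\Hom(X,\R)$ be the column space of a lift as in lemma \ref{lifts}.

\begin{lemma}\label{column}
If $b$ is any lift of $\beta$ of rank at most $r$ on $\tilde Y\times X$, where $\tilde Y\subset Y$ has codimension at most $2r$, then $C(\beta)\subset\col(b)$. In particular $C(\beta)$ is well defined. If $\beta'$ is the restriction of $\beta$ to a subrectangle $(Y',X')$ with $\dim Y'\ge7r$, then $C(\beta')=C(\beta)|_{X'}$.
\end{lemma}

\begin{proof}
Let $b_1$ be a lift on $Y_1\times X$ as in lemma \ref{lifts}. On $(Y_1\cap\tilde Y)\times X$, the form $b-b_1$ is rational of rank at most $2r$. So it vanishes on $Y''\times X$ for some $Y''$ of codimension at most $6r$ in $Y$. By (G1), $\col(b_1)=\col(b|_{Y''\times X})\subset\col(b)$. For the last statement, restrict $b_1$ to $(Y_1\cap Y')\times X'$ and use (G1) again.
\end{proof}

Exchanging rows and columns, we obtain in the same way a space $C'(\beta)\subset\Hom(Y,\R)$ whenever $\dim X\ge7r$.

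\subsection{The System of Imprimitivity}
We view $\R^n$ as $\Hom(E^*,\R)$, so that its subspaces can be restricted to any $X\subset E^*$.

\begin{proposition}\label{global}
There is a $\Gamma$-covariant observable $\cC$, with values in the real subspaces of $\R^n$ of dimension at most $r$, such that $C(\beta)=\cC|_X$ for the spectral variable $\beta$ of every rectangle $(Y,X)$ with $\dim Y\ge7r$.
\end{proposition}

\begin{proof}
We consider subspaces $X$ of dimension at most $n-7r$. Comparing $(Y,X)$ with $(X^\perp,X)$, we see from lemma \ref{column} that the observable $C_X=C(\beta)$ does not depend on $Y$, and that $C_{X'}=C_X|_{X'}$ for $X'\subset X$. If $X'$ and $X''$ have dimension at most $r+1$, then $C_{X'}$ and $C_{X''}$ commute, since both are functions of $C_{X'+X''}$.

A real subspace $C\subset\Hom(X,\R)$ of dimension at most $r$ is determined by its restrictions to subspaces of dimension at most $r+1$. Indeed, take $X_0$ of largest dimension with $C|_{X_0}=\Hom(X_0,\R)$. Then $C\to C|_{X_0}$ is bijective, and the values of its inverse at $x$ are read from $C|_{X_0+\Q x}$. It follows that all the $C_X$ commute, and almost surely they form a compatible family.

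For such a family, choose $X_0\subset E^*$ of largest dimension with $C_{X_0}=\Hom(X_0,\R)$. Each element of $C_{X_0}$ extends uniquely to an element of $C_X$, for every $X\supset X_0$. These extensions define a function on $E^*$, which is linear because any two vectors lie in one such $X$. Let $\cC$ be the space of these functions. Its restrictions are the $C_X$, and it is the only subspace of dimension at most $r$ with this property. Covariance follows from this uniqueness.
\end{proof}

In the same way there is an observable $\cC'$, with values in the subspaces of $\Hom(E,\R)$, such that $C'(\beta)=\cC'|_Y$. In general $\cC$ and $\cC'$ do not commute: for $\sigma=L^2(\R^n)$ they are the directions of position and of momentum. We now show that their rational parts do commute.

\begin{proposition}\label{imprimitivity}
There is an orthogonal decomposition $H=\bigoplus H_{R,R'}$, over the pairs with $\dim R+\dim R'\le r$, such that $\sigma(\gamma)H_{R,R'}=H_{\gamma R,\gamma R'}$. Almost surely on $H_{R,R'}$, the space $\cC|_{R^\perp}$ is $3r$-generic of dimension at most $r-\dim R-\dim R'$, and $\cC'|_{R'^\perp}$ is $3r$-generic.
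\end{proposition}

\begin{proof}
\textit{The rational parts.} The $\Q$-Zariski closure of $\cC$ in the Grassmannian is a covariant observable with countably many values. Apply lemma \ref{large}, with $V=E$, to the stabilizer of each value that occurs. Almost surely this closure is invariant under $SL(W)$, for some decomposition $E=W\oplus W'$ with $\dim W'\le2r$. So for $X\subset W'^\perp$, the dimension of $\cC|_X$ depends only on $\dim X$. Hence $\cC|_{W'^\perp}$ is $r$-generic.

Let $\cC_0$ be the set of elements of $\cC$ that vanish on some $3r$-dimensional subspace of $E^*$. Such a subspace meets $W'^\perp$ in dimension at least $r$, so $\cC_0=\cC\cap W'_\R$. Let $\mathsf R$ be the smallest subspace of $E$ whose real span contains $\cC_0$. This is a covariant function of $\cC$, and $\dim\mathsf R\le2r$. By construction $\cC|_{\mathsf R^\perp}$ is $3r$-generic. Define $\mathsf R'\subset E^*$ from $\cC'$ in the same way.

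\textit{They commute.} Choose subspaces $Y_j\subset E$ of dimension $\lfloor n/2\rfloor$, and put $X_j=Y_j^\perp$. We require that each subspace of $E$ of dimension at most $4r$ meets $Y_j$ trivially for all large $j$, and likewise for $E^*$ and $X_j$. This is possible because rational points are Zariski dense in the Grassmannian. Both $Y_j$ and $X_j$ have dimension at least $9r$.

The space $\cC_0|_{X_j}$ consists of the elements of $\cC|_{X_j}$ that vanish on a $3r$-dimensional subspace of $X_j$, and its annihilator in $X_j$ is $\mathsf R^\perp\cap X_j$. So $\mathsf R^\perp\cap X_j$ is a function of the spectral variable of $(Y_j,X_j)$, and so is $\mathsf R'^\perp\cap Y_j$. Therefore, for given $R$ and $R'$ of dimension at most $2r$, the projections attached to the events
\[\mathsf R^\perp\cap X_j=R^\perp\cap X_j\qquad\text{and}\qquad\mathsf R'^\perp\cap Y_j=R'^\perp\cap Y_j\]
commute. The first event says that $\mathsf R+Y_j=R+Y_j$. By the choice of $Y_j$, its projection converges strongly to that of the event $\mathsf R=R$. The second behaves in the same way. So $\mathsf R$ and $\mathsf R'$ commute, and we let $H_{R,R'}$ be their joint spectral subspaces.

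\textit{The dimension bound.} Let $0\ne\xi\in H_{R,R'}$, and let $(Y,X)=(Y_j,X_j)$ with $R\cap Y=0$ and $R'\cap X=0$. Then $Y_0=Y\cap R'^\perp$ and $X_0=X\cap R^\perp$ have codimensions $\dim R'$ and $\dim R$, so their dimensions are at least $7r$. If $u\in Y\otimes X$ and $1+u$ preserves $R$, then $uR\subset R\cap Y=0$, and dually for $R'$. So $\sigma(1+u)\xi\perp\xi$ unless $u\in Y_0\otimes X_0$.

By lemma \ref{translation}, almost every $\beta$ in the spectrum of $\xi$ has a lift on $Y_0\times X_0$ all of whose extensions to $Y\times X$ have rank at most $r$. If this lift has rank $\rho\le r$, some extension has rank $\rho+\dim R+\dim R'$. Thus $\rho\le r-\dim R-\dim R'$. By lemma \ref{column}, $\dim\cC|_{X_0}\le\rho$. Finally $\dim\cC|_{R^\perp}=\dim\cC|_{X_0}$, by genericity.
\end{proof}

It follows that $\sigma$ is a direct sum of representations induced from the groups $\Gamma_{R,R'}$. From now on we fix $R$ and $R'$, write $S=S_{R,R'}$, and let $\tau$ be the representation of $\Gamma_{R,R'}$ on $H_{R,R'}$. All operators and observables below live on this space.

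\subsection{The Real Part}
Call an admissible rectangle \textit{large} if both sides have dimension at least $8r$. If $X\subset R^\perp$ and $\dim X\le8r+1$, then $Y(X)=X^\perp\cap R'^\perp$ has dimension at least $8r$, and dually. So every admissible rectangle with sides of dimension at most $8r$ is contained in a large one. For a large rectangle, $C(\beta)$ and $C'(\beta)$ are almost surely $3r$-generic.

\begin{lemma}\label{realpart}
Let $(Y,X)$ be large. Almost surely there is a unique form $B=B(\beta)$ on $Y\times X$ such that $\col(B)\subset C(\beta)$ and $B$ lifts $\beta$ on $Y\times X_1$, for some $X_1$ of codimension at most $2r$. This form also lifts $\beta$ on $Y_1\times X$, for some $Y_1$ of codimension at most $2r$. It satisfies $\col(B)=C(\beta)$ and $\row(B)=C'(\beta)$, and it is compatible with restriction to large subrectangles.
\end{lemma}

\begin{proof}
If $B$ and $\tilde B$ are two such forms, then each $(B-\tilde B)(y,\cdot)$ lies in $C(\beta)$, and is rational on a subspace of dimension at least $4r$. It vanishes by (G2). This proves uniqueness, and compatibility with restriction follows.

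Lemma \ref{lifts} and its transpose give a lift $b$ on $Y_1\times X$ with $\col(b)=C(\beta)$, and a lift $b'$ on $Y\times X_1$ with $\row(b')=C'(\beta)$. On $Y_1\times X_1$ their difference is rational of rank at most $2r$. So they agree on $Y''\times X_1$ for some $Y''\subset Y_1$ of dimension at least $4r$. Applying (G1) to both forms, we get $\col(b')=C(\beta)|_{X_1}$.

Restriction to $X_1$ is injective on $C(\beta)$. Let $B(y,\cdot)$ be the element of $C(\beta)$ that extends $b'(y,\cdot)$. Then $\col(B)=C(\beta)$, and $\row(B)=\row(b')$ because the two forms have equal rank. For $y\in Y_1$, the functional $(B-b)(y,\cdot)\in C(\beta)$ is rational on $X_1$, so it is zero by (G2).
\end{proof}

For an admissible pair $(y,x)$, choose a large rectangle containing it, and define a continuous one-parameter unitary group by the functional calculus:
\[\pi_{y,x}(t)=\ee\big(t\,B(\beta)(y,x)\big).\]
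This does not depend on the rectangle. To see it, use compatibility with restriction to reduce to the rectangles $(Y(X),X)$, where $x\in X\subset R^\perp\cap y^\perp$ and $\dim X=8r$. If $\dim(X+X')=8r+1$, both rectangles can be compared with $(Y(X+X'),X+X')$. Any two choices of $X$ are joined by a chain of such steps.

Three properties are immediate from the construction. The $\pi_{y,x}(t)$ lie in the von Neumann algebra generated by $\tau$. They are additive in $y$ and in $x$, and they combine to a representation of $N_\R$ on each subrectangle of a large rectangle. Finally,
\begin{equation}\label{cov2}
\tau(\gamma)\pi_{y,x}(t)\tau(\gamma)^{-1}=\pi_{\gamma y,\,x\circ\gamma^{-1}}(t)\qquad(\gamma\in\Gamma_{R,R'}).
\end{equation}

\begin{lemma}\label{commutator}
If $(y_0,x_0)$ and $(y,x)$ are admissible and $x(y_0)=0$, then
\[[\pi_{y_0,x_0}(t),\pi_{y,x}(s)]=\pi_{y_0,x}\big(st\,x_0(y)\big).\]
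\end{lemma}

\begin{proof}
Choose a large rectangle $(Y,X)$ with $y_0,y\in Y$ and $x\in X$. Put $g=1+t\,y_0\otimes x_0$ and $T=\pi_{y_0,x_0}(t)$. For $\gamma=1+u\in N_\Gamma$, equation \eqref{cov2} gives $\tau(\gamma)^{-1}T\tau(\gamma)=\pi_{y_0,\,x_0\circ u}(t)\,T$. In other words,
\[T\tau(\gamma)T^{-1}=\beta(\gamma)\,\ee\big(B(gu)-B(u)\big).\]
Let $B_g$ be the form $u\mapsto B(gu)$, and let $\beta'=\beta\chi_{B_g-B}$. Then $Tf(\beta)T^{-1}=f(\beta')$ for every bounded Borel function $f$. In particular $\beta'$ almost surely avoids any given null set, so $C(\beta')$ and $B(\beta')$ are defined.

The form $B_g$ lifts $\beta'$ on $Y_1\times X$ and on $Y\times X_1$, and $\col(B_g)\subset C(\beta)$. By lemma \ref{column}, $C(\beta')\subset C(\beta)$. So for every $y'\in Y$, the functional $(B(\beta')-B_g)(y',\cdot)$ lies in $C(\beta)$, and is rational on a subspace of dimension at least $4r$. By (G2), $B(\beta')=B_g$. Therefore
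\[T\pi_{y,x}(s)T^{-1}=\ee\big(sB_g(y,x)\big)=\pi_{y_0,x}\big(st\,x_0(y)\big)\,\pi_{y,x}(s).\qedhere\]
\end{proof}

\begin{proposition}\label{extension}
There is a representation $\pi$ of $S$ with $\pi(1+t\,y\otimes x)=\pi_{y,x}(t)$ for all admissible $(y,x)$. It satisfies \eqref{cov}, and has rank at most $r-\dim R-\dim R'$.
\end{proposition}

\begin{proof}
Use the basis of section \ref{groupsS}, and write $\pi_{e_i,e_j^*}(t)=\ee(tA_{ij})$. These groups satisfy the relations displayed in lemma \ref{structure}. We must also show that $\ee(tA_{12})$ and $\ee(tA_{21})$ come from a representation of $SL_2(\R)$. For this we follow Howe's use of the Heisenberg group \cite{How82}.

Choose disjoint sets $I,J\subset M\setminus\{1,2\}$ of size $3r$. The matrix $D=(A_{ij})_{i\in I,j\in J}$ strongly commutes with $A_{12}$, $A_{21}$, and all the $A_{i\alpha}$ and $A_{\alpha j}$ with $\alpha\in\{1,2\}$, $i\in I$, $j\in J$. After disintegrating, we may assume that $D$ is a scalar matrix. Let $a$ be its rank, and $D_0$ an invertible $a\times a$ submatrix, indexed by $I_0\times J_0$. For $\alpha\in\{1,2\}$ and $i\in I_0$ put
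\[Q_{\alpha i}=A_{i\alpha},\qquad P_{\alpha i}=\sum_{j\in J_0}A_{\alpha j}(D_0^{-1})_{ji}.\]
By lemma \ref{commutator} these operators satisfy the canonical commutation relations, in Weyl's form. By the Stone--von Neumann theorem, they are the positions and momenta on a multiple of $L^2(\R^a\oplus\R^a)$.

The forms $B$ have $3r$-generic row and column spaces, so they attain their rank on every $3r\times3r$ subrectangle. Hence the matrix $(A_{ij})$ indexed by $(I\cup\{1\})\times(J\cup\{2\})$ also has rank $a$ almost surely, which means that $A_{12}=\sum_iP_{1i}Q_{2i}$. In the same way $A_{21}=\sum_iP_{2i}Q_{1i}$. These two operators generate the linear action of $SL_2(\R)$ on $\R^a\oplus\R^a$. So lemma \ref{structure} gives a representation $\pi$ of $S$ with $\pi(e_{ij}(t))=\ee(tA_{ij})$.

Now let $(y,x)$ be any admissible pair. The space $R'^\perp\cap x^\perp$ is spanned by vectors with at most two non-zero coordinates. By additivity, in proving that $\pi(1+t\,y\otimes x)=\pi_{y,x}(t)$ we may assume that $y$ is such a vector, and then that $x$ is one too. Choose $l\in M$ outside both supports. The pairs $(y,e_l^*)$ and $(e_l,x)$ lie in admissible coordinate rectangles, so the identity holds for them. Taking commutators, it holds for $(y,x)$.

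Equation \eqref{cov} now follows from \eqref{cov2}. The bound on the rank can be tested on rectangles of size $(r+1)\times(r+1)$, where it follows from proposition \ref{imprimitivity} because $\col(B)=\cC|_X$.
\end{proof}

\subsection{The Finite Part}
For $\gamma\in S\cap\Gamma$ put $\phi(\gamma)=\pi(\gamma)^{-1}\tau(\gamma)$. By \eqref{cov} these operators commute with $\pi(S)$, so $\phi$ is a representation. On a large rectangle its spectral variable is $\beta\chi_B^{-1}$. By lemma \ref{realpart}, this character has finite order on $Y_1\times X$ and on $Y\times X_1$. It remains to deal with the corner that these two subrectangles miss.

\begin{lemma}\label{torsion}
For every admissible transvection $z=1+y\otimes x\in\Gamma$, the spectral measure of $\phi(z)$ is concentrated on the roots of unity.
\end{lemma}

\begin{proof}
Let $H'$ be the spectral subspace of $\phi(z)$ for the complement of the roots of unity, and suppose that $H'\ne0$. The pairing between $R'^\perp\cap x^\perp$ and $R^\perp\cap y^\perp$ has rank at least $n-r-2$. Choose subspaces $Y$ and $X$ of these two spaces, of dimension $4r+1$, that are in perfect duality. The rectangles $(Y,\Q x)$ and $(\Q y,X)$ are contained in large ones, and their groups commute with $z$.

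It follows that $H'$ is the closed span of vectors, each of which is fixed under $\phi$ by a lattice in $1+Y_1\otimes x$, for some $Y_1\subset Y$ of codimension at most $2r$. The same holds with lattices in $1+y\otimes X_1$. So we can find $\xi\in H'$ of the first kind and $\eta\in H'$ of the second kind with $\langle\xi,\eta\rangle\ne0$. The corresponding $Y_1$ and $X_1$ have dimension at least $2r+1$, so they do not annihilate each other. Passing to powers, we get $u,v\in S\cap\Gamma$, both commuting with $z$, such that
\[\phi(u)\xi=\xi,\qquad\phi(v)\eta=\eta,\qquad[u,v]=z^j\quad\text{for some integer }j\ne0.\]

Let $P$ be the projection of $H'$ on the $\phi(u)$-fixed vectors. For $k\ne0$,
\[P\phi(v^k)P=P\phi(uv^ku^{-1})P=\phi(z)^{jk}P\phi(v^k)P.\]
Since $\phi(z)^{jk}-1$ is injective on $H'$, we get $P\phi(v^k)P=0$. So the vectors $\phi(v^k)\xi$ are pairwise orthogonal. But they all have the same non-zero inner product with $\eta$, which contradicts Bessel's inequality.
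\end{proof}

\begin{proof}[End of the proof of theorem \ref{classification}]
If $r=0$, take $R=R'=0$, the trivial $\pi$, and $\phi=\tau=\sigma$. Lemma \ref{torsion} then holds by hypothesis, and the rest of the argument applies to all $r$.

A unitary operator with pure point spectrum generates a relatively compact group in the strong topology. By lemmas \ref{structure}(2) and \ref{torsion}, the image of $\phi$ is relatively compact. Hence $\phi$ is a sum of finite dimensional representations. In each of them the admissible transvections have finite order, so by lemma \ref{structure}(2) each has finite image.

Let $\Lambda_j$ be the intersection of the subgroups of index at most $j$ in the finitely generated group $S\cap\Gamma$. It has finite index, and it is normal in $\Gamma_{R,R'}$. By \eqref{cov}, the space $H_j$ of $\phi(\Lambda_j)$-fixed vectors is invariant under $\tau$, and hence also under $\pi$. The $H_j$ increase and their union is dense. So $H_{R,R'}$ is the sum of $H_1$ and the spaces $H_j\ominus H_{j-1}$, and on each of these $\tau$ agrees with $\pi$ on some $\Lambda_j$.
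\end{proof}

\section{The Top of the Unitary Dual of the Lattice}\label{sec5}

We finish by spelling out the case $r=1$.

\begin{theorem}\label{top}
Let $n\ge19$, and let $\sigma$ be an irreducible representation of $\Gamma$ with $p(\sigma)\ge n+2$. Then one of the following holds.
\begin{enumerate}
\item $\sigma\cong\pi|_\Gamma\otimes\phi$, where $\pi\in\hat G$ has rank at most one and $\phi$ has finite image.
\item $\sigma$ is induced from a finite image representation of the stabilizer in $\Gamma$ of a rational line or hyperplane.
\end{enumerate}
There is a Type I ideal of $C^*(\Gamma)$ on which none of these $\sigma$ vanishes. In particular $\sigma(C^*(\Gamma))$ contains the compact operators, and an irreducible representation that is weakly equivalent to $\sigma$ is equivalent to it.
\end{theorem}

\begin{proof}
Let $\mathcal J\subset C^*(\Gamma)$ be the common kernel of the representations $\rho$ for which $\Ind_\Gamma^G\rho$ is tempered on $L_1$. Induction and restriction preserve weak containment, so these are exactly the representations that vanish on $\mathcal J$. Since $p_1=n(n-1)/(n-2)<n+2$, proposition \ref{decay}(2) shows that $\sigma$ does not vanish on $\mathcal J$.

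By proposition \ref{decay}(1), every representation of $\Gamma$ that is non-degenerate on $\mathcal J$ has rank at most one. Consider one of its summands $\Ind_{\Gamma_{R,R'}}^\Gamma\tau$ from theorem \ref{classification}.

Suppose that $R=R'=0$. As $\pi(G)\subset\tau(\Gamma)''$, the algebra $\tau(\Gamma)''$ is generated by $\pi(G)$ and the finite group $\phi(\Gamma)$, which commute. It is of Type I, because the product of $G$ and a finite group is of Type I. If $\tau$ is irreducible we are in case (1), as in the proof of theorem \ref{main}.

Otherwise $\Gamma_{R,R'}$ is the stabilizer of a line or a hyperplane, and contains $S_{R,R'}\cap\Gamma$ with index at most two. The representation $\pi$ has rank zero, so it is trivial, and $\tau$ has finite image. This gives case (2). The group $\Gamma_{R,R'}$ is its own commensurator in $\Gamma$, since its orbits on the other lines, respectively hyperplanes, are infinite. By Mackey's irreducibility criterion \cite[\S1.F]{BH}, the summand is a direct sum of irreducible representations, so it is of Type I.

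Hence all representations of $\mathcal J$ are of Type I. The last statement follows from Glimm's theorem \cite[9.1 and 4.1.10]{Dix}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES \textbf{33} (1967).
\bibitem{Bek07} B. Bekka, \emph{Operator-algebraic superrigidity for $SL_n(\Z)$, $n\ge3$}, Invent. Math. \textbf{169} (2007).
\bibitem{Bek19} B. Bekka, \emph{Infinite characters on $GL_n(\mathbf Q)$, on $SL_n(\mathbf Z)$, and on groups acting on trees}, arXiv:1806.10110.
\bibitem{BH} B. Bekka and P. de la Harpe, \emph{Unitary representations of groups, duals, and characters}, Amer. Math. Soc., 2020.
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.
\bibitem{BV} M. E. B. Bekka and A. Valette, \emph{Lattices in semi-simple Lie groups, and multipliers of group $C^*$-algebras}, Ast\'erisque \textbf{232} (1995).
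\bibitem{BoH} R. Boutonnet and C. Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. IH\'ES \textbf{133} (2021).
\bibitem{Bur} M. Burger, \emph{Kazhdan constants for $SL(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991).
\bibitem{CK} D. Carter and G. Keller, \emph{Bounded elementary generation of $SL_n(\mathcal O)$}, Amer. J. Math. \textbf{105} (1983).
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).
\bibitem{CS} M. Cowling and T. Steger, \emph{The irreducibility of restrictions of unitary representations to lattices}, J. Reine Angew. Math. \textbf{420} (1991).
\bibitem{Dix} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.
\bibitem{Fla} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962).
\bibitem{Fol} G. B. Folland, \emph{A course in abstract harmonic analysis}, CRC Press, 1995.
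\bibitem{Gor} Y. Gorfine, \emph{A spectral gap absorption principle}, arXiv:2504.07845.
\bibitem{How81} R. Howe, \emph{Automorphic forms of low rank}, in Lecture Notes in Math. \textbf{880}, Springer, 1981.
\bibitem{How82} R. Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in Harmonic analysis and group representations, Liguori, 1982.
\bibitem{dLS} T. de Laat and T. Siebenand, \emph{Exotic group $C^*$-algebras of simple Lie groups with real rank one}, Ann. Inst. Fourier \textbf{71} (2021).
\bibitem{Li} J.-S. Li, \emph{On the classification of irreducible low rank unitary representations of classical groups}, Compositio Math. \textbf{71} (1989).
\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{Mil} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Princeton Univ. Press, 1971.
\bibitem{Mos} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956).
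\bibitem{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002).
\bibitem{SW} E. Samei and M. Wiersma, \emph{Exotic $C^*$-algebras of geometric groups}, J. Funct. Anal. \textbf{286} (2024).
\bibitem{Sca} R. Scaramuzzi, \emph{A notion of rank for unitary representations of general linear groups}, Trans. Amer. Math. Soc. \textbf{319} (1990).
\bibitem{Ste} R. Steinberg, \emph{Some consequences of the elementary relations in $SL_n$}, Contemp. Math. \textbf{45} (1985).
\bibitem{Tho} E. Thoma, \emph{Eine Charakterisierung diskreter Gruppen vom Typ I}, Invent. Math. \textbf{6} (1968).
\end{thebibliography}
\end{document}
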